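\documentclass[hidelinks,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{mydef}{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\D}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{On the eigenvalues of the Fox--Li finite convolution operator: a Weyl law with exponent $2/3$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the limiting distribution of the eigenvalues of the finite convolution operator with kernel $\sqrt{\omega/\pi i}\,e^{i\omega x^2}$, the Fox--Li operator of laser theory. As $\omega\to\infty$, the number of eigenvalues of modulus greater than $r\in(0,1)$ is asymptotic to $\frac32\omega^{2/3}(\log r^{-2})^{1/3}$, and their arguments are equidistributed. In particular, the spectrum converges to the closed unit disc.
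\end{abstract}

\tableofcontents

\section{Introduction}

Spectral questions about finite convolution operators
\begin{equation*}
(Ku)(x)=\int_{-1}^1k(x-y)u(y)\D y
\end{equation*}
arise throughout optics and signal processing. For a large class of real even kernels the asymptotics of the eigenvalues was found by Widom \cite{W}, who compared $K$ with operators that commute with a differential operator. Grabovsky and Hovsepyan \cite{GH1,GH2} proposed to carry this program over to complex-valued kernels. Working with second order differential operators, they classified the solutions of $KL=LK$ and, for self-adjoint $K$, of the sesquicommutation relation $\overline KL_1=L_2K$. Relations of the latter type give information about $K^*K$. When $K$ is far from normal, they leave open the question of where the eigenvalues of $K$ are.

The best known instance of this difficulty is the operator
\begin{equation}\label{FL}
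(K_\omega u)(x)=\sqrt{\frac{\omega}{\pi i}}\int_{-1}^1e^{i\omega(x-y)^2}u(y)\D y,\qquad\omega>0,
\end{equation}
on $L^2(-1,1)$, where $\sqrt i=e^{i\pi/4}$. It was introduced by Fox and Li \cite{FL} in 1961. Its eigenfunctions are the modes of a laser resonator with two parallel plane mirrors, and $1-|\lambda|^2$ is the fraction of energy that the mode with eigenvalue $\lambda$ loses in one passage. Since $K_\omega$ is a compression of a unitary convolution, $\|K_\omega\|\le1$. It satisfies a relation much like sesquicommutation:
\begin{equation*}
K_\omega L=\overline LK_\omega,\qquad L=e^{-i\omega x^2}\left[-\tfrac{\mathrm d}{\mathrm dx}(1-x^2)\tfrac{\mathrm d}{\mathrm dx}+4\omega^2x^2\right]e^{i\omega x^2}.
\end{equation*}
Accordingly, its singular functions are prolate spheroidal wave functions times $e^{\pm i\omega x^2}$, and $4\omega/\pi+O(\log\omega)$ singular values exceed a given $r\in(0,1)$ (cf.\ \cite{LW,BBIN}).

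Much less is known about the eigenvalues. Their existence was proved by Newman and Morgan \cite{NM}. In computations they lie along a spiral, which starts near $1$ and acquires more turns as $\omega$ grows (see \cite{BBIN,TE}). A formal calculation of Vainshtein \cite{V} describes the beginning of this spiral. Landau \cite{La} proved that for large $\omega$ every point of the unit circle is an approximate eigenvalue, and B\"ottcher, Grudsky, Huybrechs and Iserles \cite{BGHI} found the asymptotics of $\operatorname{tr}K_\omega^j$ for fixed $j$. The limiting behavior of the spectrum as a whole is left open in the surveys \cite{BBIN,BGI}. To our knowledge, even the order of magnitude of the number of eigenvalues outside a fixed disc $|\lambda|\le r$ has not been determined.

In Theorem~\ref{THM main} we show that this number is of order $\omega^{2/3}$, and we find the limiting distribution explicitly. The theorem follows from the asymptotics of the Fredholm determinant of $K_\omega$ in the whole plane (Theorem~\ref{THM det}). The operator $L$ is not used. Its role is taken by a first order differential relation that involves the spectral parameter (Proposition~\ref{PROP identities}).

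\begin{remark}
In terms of the resonator the result has a simple form. For large $\omega$, the $n$-th mode retains in one passage the fraction $\exp\left(-\frac{8n^3}{27\omega^2}\right)+o(1)$ of its energy, uniformly in $n$.
\end{remark}

\section{Preliminaries}

We use the parameters
\begin{equation*}
\ell=\sqrt{8\omega},\qquad\rho=\ell^{1/3},\qquad M=\ell^{2/3},\qquad\text{so that}\quad M^2=4\omega^{2/3}.
\end{equation*}
In all estimates $\ell$ is large, and $C,c$ denote positive constants independent of $\ell$. An affine change of variable turns \eqref{FL} into the operator on $L^2(0,1)$ with kernel $\ell(2\pi i)^{-1/2}e^{i\ell^2(x-y)^2/2}$. Hence
\begin{equation*}
D(z)=\det(I-zK_\omega)
\end{equation*}
is an entire function of $z$ and $\ell$. Its zeros in $z$ are the reciprocals of the nonzero eigenvalues. The trace and the Hilbert--Schmidt norm of $K_\omega$ are $O(\ell)$, so
\begin{equation}\label{crude D}
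D(0)=1,\qquad|D(z)|\le e^{C\ell^2}\quad\text{on bounded sets}.
\end{equation}

Let $\sigma$ be a finite complex measure on $\CC$ such that $|\xi+\eta|$ is bounded away from zero for $\xi,\eta$ in its support. Define
\begin{equation*}
(A_\sigma u)(\xi)=\int\frac{u(\eta)\D\sigma(\eta)}{\xi+\eta},\qquad u\in L^2(|\sigma|).
\end{equation*}
We regard $A_\sigma$ as an operator on $L^2(|\sigma|)$, but also use this formula for $\xi$ outside the support. By Cauchy's determinant formula, the Fredholm determinants of $I\pm A_\sigma$ are
\begin{equation}\label{series}
\tau_\pm(\sigma)=\sum_{n\ge0}\frac{(\pm1)^n}{n!}\int\prod_j\frac1{2\eta_j}\prod_{j<k}\left(\frac{\eta_j-\eta_k}{\eta_j+\eta_k}\right)^2\D\sigma(\eta_1)\cdots\D\sigma(\eta_n).
\end{equation}
If $\sigma$ is supported in the right half-plane, the identity $(\xi+\eta)^{-1}=\int_0^\infty e^{-(\xi+\eta)t}\D t$ factors $A_\sigma$ into two Hilbert--Schmidt operators. For multiplication by a bounded function $b$ this gives the trace norm bound
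\begin{equation}\label{trace}
\|bA_\sigma b\|_1\le\int\frac{|b(\xi)|^2}{2\Re\xi}\D|\sigma|(\xi).
\end{equation}

We need the continuous analogue of the Borodin--Okounkov identity, in the following special case.

\begin{lemma}[Basor and Chen \cite{BC}]\label{LEM BC}
Let $k$ be an even Schwartz function such that $\varphi(t)=1-\int k(x)e^{itx}\D x$ has no real zeros. Write $\varphi(t)=\exp\int s(x)e^{itx}\D x$ with $s$ an even Schwartz function, and set
\begin{equation*}
\varphi_+(t)=\exp\int_0^\infty s(x)e^{itx}\D x,\qquad h(x)=\frac1{2\pi}\int_\RR\left(\frac{\varphi_+(t)}{\varphi_+(-t)}-1\right)e^{itx}\D t.
\end{equation*}
If $K$ has kernel $k(x-y)$ on $L^2(0,a)$ and $H$ has kernel $h(a+x+y)$ on $L^2(0,\infty)$, then
\begin{equation*}
\det(I-K)=\exp\left(as(0)+\int_0^\infty xs(x)^2\D x\right)\det(I-H^2).
\end{equation*}
\end{lemma}

We also use a standard estimate of Cartan type.

\begin{lemma}\label{LEM Cartan}
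Let $g$ be holomorphic in $|\zeta|\le4r$, let $g_0=\max_{|\zeta|\le r}|g|>0$, and assume $|g|\le e^\Lambda g_0$ with $\Lambda\ge1$. Then in the disc $|\zeta|\le2r$
\begin{enumerate}
\item[(i)] the set where $|g|<e^{-t\Lambda}g_0$ has area at most $Ce^{-ct}r^2$, for every $t>0$;
\item[(ii)] the mean value of $|g'/g|^{3/2}$ is at most $(C\Lambda/r)^{3/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $r=g_0=1$. By Jensen's formula $g$ has $n\le C\Lambda$ zeros $\zeta_j$ in $|\zeta|\le3$. By the maximum principle and Harnack's inequality, $\log|g|=\sum\log|\zeta-\zeta_j|+v$, where $v$ and its gradient are $O(\Lambda)$ in $|\zeta|\le2$. Now (ii) follows from Minkowski's inequality. By H\"older's inequality the integral of $\prod|\zeta-\zeta_j|^{-1/n}$ over the disc is at most $C$, and (i) follows from Chebyshev's inequality.
\end{proof}

The plan of the proof is as follows. We continue Lemma~\ref{LEM BC} analytically in the length of the interval, and express $D$ through two series \eqref{series} in which $\sigma$ is essentially a discrete measure. The largest term of each series has size $e^{cM^2}$. It is found from a constrained energy problem, as in the work of Lax and Levermore \cite{LL} and Rakhmanov \cite{R}. In their setting the terms are positive. Here they oscillate rapidly, and the main task is to show that they do not cancel. After the largest term is factored out, there remains a determinant that is effectively of size $O(M)$. We prove that $O(M/\log^6\ell)$ of its singular values are smaller than $e^{-M^{0.9}}$. We then prove that, at some point of every disc in $|z|>1$, none is smaller than $e^{-CM\log^5\ell}$. Thus cancellation costs only a factor $e^{-o(M^2)}$ at those points, and subharmonicity of $\log|D|$ does the rest.

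\section{Main Results}

\begin{mydef}
Let $\lambda_1,\lambda_2,\dots$ be the nonzero eigenvalues of $K_\omega$, repeated according to algebraic multiplicity and ordered by decreasing modulus (and followed by zeros, should there be finitely many). For $0<r<1$ and an arc $J$ of the unit circle, of length $|J|$, we denote by $\mathcal N_\omega(r,J)$ the number of $n$ such that $|\lambda_n|>r$ and $\lambda_n/|\lambda_n|\in J$.
\end{mydef}

\begin{thm}[Distribution of eigenvalues]\label{THM main}
For every $0<r<1$ and every arc $J$,
\begin{equation*}
\lim_{\omega\to\infty}\frac{\mathcal N_\omega(r,J)}{\omega^{2/3}}=\frac{|J|}{2\pi}\cdot\frac32\left(\log\frac1{r^2}\right)^{1/3}.
\end{equation*}
\end{thm}

\begin{remark}\mbox{}
\begin{enumerate}
\item[(i)] The limiting measure is absolutely continuous. The traces $\operatorname{tr}K_\omega^j$, which are of order $\omega^{1/2}$ by \cite{BGHI}, do not detect it, because it is rotation invariant.
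\item[(ii)] In Vainshtein's calculation $-\log|\lambda_n|$ is proportional to $n^2\omega^{-3/2}$. If this persisted along the spiral, the number of eigenvalues in $|\lambda|>r$ would be of order $\omega^{3/4}$. The theorem rules this out.
\item[(iii)] We do not obtain a rate of convergence, and we do not resolve individual turns of the spiral.
\end{enumerate}
\end{remark}

Since $|\lambda_n|$ is monotone and $\|K_\omega\|\le1$, the theorem has the following direct consequence.

\begin{corollary}
As $\omega\to\infty$, the spectrum of $K_\omega$ converges in the Hausdorff metric to the closed unit disc, and
\begin{equation*}
\sup_{n\ge1}\left||\lambda_n|-\exp\left(-\frac{4n^3}{27\omega^2}\right)\right|\to0.
\end{equation*}
\end{corollary}

\begin{thm}[Fredholm determinant]\label{THM det}
With $\log_+=\max(\log,0)$, we have as $\omega\to\infty$
\begin{equation*}
\omega^{-2/3}\log|\det(I-zK_\omega)|\to U(z):=\tfrac9{16}\left(2\log_+|z|\right)^{4/3}\qquad\text{in }L^1_{\mathrm{loc}}(\CC).
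\end{equation*}
\end{thm}

\section{Relations for the determinant}\label{SECT relations}

In this section we derive an exact formula for $D(z)$ when $|z|>1$, and two identities that go with it. Write
\begin{equation*}
z=e^{iE},\qquad E=\theta-i\gamma,\qquad\theta>0,\quad\gamma=\log|z|>0.
\end{equation*}
Fix such a point $E_*=\theta_*-i\gamma_*$. Choose $\alpha\in(0,\frac\pi2)$ with $\arg(E_*-2\pi)<-2\alpha<\arg E_*$, the arguments being taken in $(-\pi,0)$. Let $\Delta$ be any closed disc centered at $E_*$, of radius at most $1$, on which all these inequalities remain true. From now on $E\in\Delta$. Constants may depend on $\Delta$ and $\alpha$, but not on $E$.

The symbol of $I-zK_\omega$, after rescaling the interval to $(0,\ell)$, is $\phi(\xi)=1-e^{i(E-\xi^2/2)}$. Its zeros are $\pm\xi_m$, $m\in\ZZ$, where
\begin{equation*}
\xi_m^2=2E+4\pi m,\qquad\xi_m\in\Pi:=\{\xi:\Im(e^{i\alpha}\xi)>0\}.
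\end{equation*}
We call the $\xi_m$ \emph{nodes}. They lie in a sector of opening less than $\pi$, so $|\xi_m+\xi_n|\ge c(|\xi_m|+|\xi_n|)$. Moreover, $|\xi_m|\asymp(1+|m|)^{1/2}$ and
\begin{equation}\label{nodes}
\begin{cases}
|\arg\xi_m|\le\frac\pi4-c,\quad\Im\xi_m=-\gamma/\Re\xi_m,&m\ge0,\\
\Im\xi_m\ge c|\xi_m|,\quad|\Re\xi_m|\le C,&m<0.
\end{cases}
\end{equation}
The function $\varphi(t)=\phi(e^{-i\alpha}t)$ satisfies the hypotheses of Lemma~\ref{LEM BC}. Set $\Phi(\xi)=\varphi_+(e^{i\alpha}\xi)$. Then $\Phi$ and $1/\Phi$ are bounded in $\overline\Pi$. The relation $\Phi(\xi)\Phi(-\xi)=\phi(\xi)$ extends $\Phi$ to an entire function with simple zeros at the points $-\xi_m$. Since $\phi$ is bounded in the fourth quadrant, $\Phi$ is also bounded in the right half-plane. Define the weights
\begin{equation}\label{weights}
w_m=e^{i\ell\xi_m}\frac{\Phi(\xi_m)}{\Phi'(-\xi_m)}=\frac{i}{\xi_m}e^{i\ell\xi_m}\Phi(\xi_m)^2.
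\end{equation}
For real $\ell>0$ we get from \eqref{nodes}
\begin{equation}\label{size w}
|w_m|\asymp|\xi_m|^{-1}e^{\gamma\ell/\Re\xi_m}\quad(m\ge0),\qquad|w_m|\le Ce^{-c\ell|\xi_m|}\quad(m<0).
\end{equation}

The weights are not summable, so we replace the tail by a contour integral. Choose $T\in[2\ell,3\ell]$ with $T^2\in2\theta_*+2\pi+4\pi\ZZ$. Let $\Gamma$ be the branch $\Re\xi^2=T^2$, $\Re\xi>0$ of a hyperbola, oriented downwards, and let $m_T\asymp\ell^2$ be the index of the last node to its left. Set
\begin{equation}\label{nu}
\nu=\sum_{m\le m_T}w_m\delta_{\xi_m}+\frac1{2\pi i}\,\frac{e^{i\ell\xi}\Phi(\xi)^2}{1-e^{i(\xi^2/2-E)}}\D\xi\Big|_\Gamma,\qquad\tau_\pm=\tau_\pm(\nu).
\end{equation}
At $\xi=x+iy\in\Gamma$ the number $e^{i(\xi^2/2-E)}$ has negative real part and modulus $e^{-xy-\gamma}$. As $x\ge2\ell$, the density of $\nu$ on $\Gamma$ is $O(e^{-\ell|y|})$. Let $X$ be the support of $\nu$, and let
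\begin{equation*}
X_0=\{\xi_0,\dots,\xi_{m_T}\}\cup\{\xi\in\Gamma:|\Im\xi|\le\ell\}.
\end{equation*}
Then $|\xi+\eta|\ge c$ for $\xi,\eta\in X$, and
\begin{equation}\label{X0}
X_0\subset\{c\le|\xi|\le4\ell,\ |\arg\xi|\le\tfrac\pi4\},\qquad|\nu|(X\setminus X_0)\le e^{-c\ell}.
\end{equation}
The operator $A_\nu$ is of trace class, by \eqref{trace} applied on $\Gamma$ and because $\sum_{m\le m_T}|w_m|^{1/2}<\infty$.

\begin{prop}\label{PROP formula}
There are functions $c_0,c_1$, bounded on $\Delta$ and independent of $\ell$, such that
\begin{equation*}
D(e^{iE})=e^{c_0(E)+c_1(E)\ell}\,\tau_+\tau_-.
\end{equation*}
\end{prop}

\begin{proof}
Let first $\ell=e^{i\alpha}a$ with $a>0$. After rescaling to $(0,a)$, the function $D$ is the determinant in Lemma~\ref{LEM BC} for $\varphi(t)=\phi(e^{-i\alpha}t)$. With $t=e^{i\alpha}\xi$ we have
\begin{equation*}
\varphi_+(t)/\varphi_+(-t)-1=(\Phi^2-1)+\Phi^2(1/\phi-1).
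\end{equation*}
The first term does not contribute to $h(x)$ for $x>0$. The second is bounded on large semicircles in $\Pi$ that pass between the nodes, and has Gaussian decay near their ends. Since $\phi'(\xi_m)=i\xi_m$, the residue theorem gives
\begin{equation*}
h(a+x)=-ie^{i\alpha}\sum_{m\in\ZZ}w_me^{it_mx},\qquad t_m=e^{i\alpha}\xi_m,\quad x\ge0.
\end{equation*}
Now $-ie^{i\alpha}\int_0^\infty e^{i(t_m+t_n)x}\D x=(\xi_m+\xi_n)^{-1}$. Hence $\det(I\pm H)=\tau_\pm(\nu_\infty)$, where $\nu_\infty=\sum_{m\in\ZZ}w_m\delta_{\xi_m}$. This proves the formula with $\nu_\infty$ in place of $\nu$. It extends analytically to the quadrant $0<\arg\ell<\frac\pi2$, where the weights decay exponentially in $|\xi_m|$.

Fix $T$, and let $\ell$ be in this quadrant with $\Re\ell\le T/2$. The density in \eqref{nu} is $O(e^{-|y|\Re\ell-x\Im\ell})$, both on $\Gamma$ and on the analogous hyperbolas to its right. By the residue theorem, the integral against it of any function $g$ that is bounded and holomorphic on and to the right of $\Gamma$ equals $\sum_{m>m_T}w_mg(\xi_m)$. Applying this in each variable of \eqref{series} gives $\tau_\pm(\nu_\infty)=\tau_\pm(\nu)$. Finally, $\nu$ converges in total variation as $\Im\ell\downarrow0$, so the formula persists for real $\ell$.
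\end{proof}

When $\tau_+\tau_-\ne0$, let $f_\pm=(I\pm A_\nu)^{-1}1$. We extend these functions off $X$ by
\begin{equation}\label{f}
f_\pm(\xi)=1\mp\int\frac{f_\pm(\eta)\D\nu(\eta)}{\xi+\eta},\qquad\text{so that}\quad\Res_{-\xi_m}f_\pm=\mp w_mf_\pm(\xi_m).
\end{equation}
The second identity below is a form of the Lax equation for sine kernel determinants with a weight depending on $\xi^2/2-E$; see \cite{IIKS,CT}. We derive it directly.

\begin{prop}\label{PROP identities}
Let $\psi_\pm=e^{i\ell\xi/2}\Phi f_\pm$ and $\nabla=\partial_\xi+\xi\partial_E$. For $|\xi|<\ell$ we have
\begin{gather}
f_+(\xi)f_-(-\xi)+f_+(-\xi)f_-(\xi)=2,\label{Wronskian}\\
\nabla\psi_+=\beta\,\psi_-,\label{Lax}
\end{gather}
where $\beta$ does not depend on $\xi$.
\end{prop}

\begin{proof}
As in the previous proof, it suffices to treat $0<\arg\ell<\frac\pi2$, where $\nu$ may be replaced by $\nu_\infty$. By \eqref{f} the poles on the left of \eqref{Wronskian} cancel. The left side tends to $2$ on large circles that pass between the nodes, so it equals $2$.

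Since $\nabla\phi=0$, the function $\nabla\Phi/\Phi$ is even in $\xi$. It is holomorphic and bounded in $\overline\Pi$, as one sees by integrating by parts in the definition of $\varphi_+$. Hence it is independent of $\xi$. Further, $\partial_E\xi_m=1/\xi_m$, so for any function $r(E)$
\begin{equation*}
\nabla\frac{r}{\xi+\xi_m}=r'-\frac{\xi_mr'+r/\xi_m}{\xi+\xi_m}.
\end{equation*}
It follows that $\nabla\psi_+=e^{i\ell\xi/2}\Phi g$, where $g=\beta+\sum r_m/(\xi+\xi_m)$, with $r_m$ decaying exponentially in $|\xi_m|$. By \eqref{weights}, the residue condition in \eqref{f} says that $\psi_+(-\xi_m)=-\psi_+(\xi_m)$. Differentiating this in $E$ we get $(\nabla\psi_+)(-\xi_m)=(\nabla\psi_+)(\xi_m)$, that is, $r_m=w_mg(\xi_m)$. Thus $(I-A_{\nu_\infty})g=\beta$, and $g=\beta f_-$.
\end{proof}

\section{Reduction to the dominant term}

In this section we factor the largest term out of the series for $\tau_\pm$, and compute its size. For $S\subset\{0,\dots,m_T\}$ let
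\begin{equation*}
a_S=\prod_{m\in S}\frac{w_m}{2\xi_m}\prod_{\substack{m,n\in S\\m<n}}\left(\frac{\xi_m-\xi_n}{\xi_m+\xi_n}\right)^2.
\end{equation*}
By \eqref{nodes} the factors of the second product have modulus at most $1$, so
\begin{equation}\label{submult}
|a_{S'\cup S''}|\le|a_{S'}|\,|a_{S''}|\qquad\text{for disjoint }S',S''.
\end{equation}
From now on $S$ denotes a set, depending on $E$ and $\ell$, that maximizes $|a_S|$.

\begin{lemma}\label{LEM S}
For every $Y>0$, the set $S$ has at most $C\ell/Y$ elements with $|\xi_m|\ge Y$. Moreover, $|S|\le CM$.
\end{lemma}

\begin{proof}
We may assume $Y\le4\ell$. Let $S'=\{m\in S:Y\le|\xi_m|<2Y\}$ have $n$ elements. Maximality and \eqref{submult} give $|a_{S'}|\ge1$. On the other hand, $|a_{S'}|\le(Ce^{C\ell/Y})^n(1-c)^{n(n-1)}$ by \eqref{size w}. So $n\le C\ell/Y$, and the first claim follows by summing over dyadic ranges. For the second, take $Y=\rho$ and note that $O(M)$ nodes have modulus less than $\rho$.
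\end{proof}

\subsection{Factoring out the dominant term}

We reflect the nodes of $S$ through the origin. This device is familiar from the theory of discrete orthogonal polynomials (cf.\ \cite{BKMM}). Set
\begin{equation*}
B(\xi)=\prod_{m\in S}\frac{\xi-\xi_m}{\xi+\xi_m},\qquad\mu=B^2\nu-\sum_{m\in S}\frac{\delta_{-\xi_m}}{w_mB'(\xi_m)^2},\qquad A=A_\mu.
\end{equation*}
The atoms of $\mu$ are at $\eta_m=-\xi_m$ for $m\in S$ and at $\eta_m=\xi_m$ for $m\notin S$. We denote their masses by $\mu_m$.

\begin{lemma}\label{LEM flip}\mbox{}
\begin{enumerate}
\item[(i)] $\tau_\pm=(\pm1)^{|S|}a_S\,\tau_\pm(\mu)$.
\item[(ii)] $|B|\le e^{CM}$ on $X$, \ $|\mu|(\CC)\le\ell^C$ and $|\mu|(X\setminus X_0)\le e^{-c\ell}$. The kernel of $A$ is bounded by $C\ell$, so $\|A\|\le\ell^C$.
\item[(iii)] $I\pm A=(I\pm A')(I+A''_\pm)$, where $\|A'\|_1\le\frac12$, and $A''_\pm$ has rank at most $CM$ and norm at most $\ell^C$. In particular, $\log|\tau_\pm(\mu)|\le CM\log\ell$.
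\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $b(\xi)=\frac{\xi-a}{\xi+a}$. From \eqref{series},
\begin{equation*}
\tau_\pm(\sigma+w\delta_a)=\tau_\pm(\sigma)\pm\frac w{2a}\tau_\pm(b^2\sigma)=\pm\frac w{2a}\,\tau_\pm\left(b^2\sigma-\frac{4a^2}w\delta_{-a}\right).
\end{equation*}
Apply this to the nodes of $S$ one after another, using $b(-\xi)=1/b(\xi)$ and $b'(a)=1/(2a)$.

(ii) Let $0\le m\le m_T$. Adding $m$ to $S$, or removing it from $S$, multiplies $|a_S|$ by $|\mu_m/2\xi_m|$. Hence $|\mu_m|\le2|\xi_m|\le8\ell$. On $\Gamma$ and at the nodes with $m\ge0$ we have $|B|\le1$. At the other nodes $|B|\le C^{|S|}\le e^{CM}$. As $M=o(\ell)$, the bounds on $\mu$ follow from \eqref{size w} and \eqref{X0}. For $m\in S$ and $\xi\in X\setminus\{\xi_m\}$ we have $|\xi^2-\xi_m^2|\ge c$. So $|\xi-\xi_m|\ge c/\ell$, which bounds the kernel.

(iii) The rows and columns of $A$ indexed by $S$ form an operator of rank at most $2|S|$. Those indexed by $m<0$ have total trace norm at most $\ell^C\sum_{m<0}|\mu_m|^{1/2}=o(1)$. What remains is $A_\sigma$, where $\sigma$ is supported in $|\arg\xi|\le\frac\pi4$. Let $b(\xi)=\left(\frac{\xi-\sqrt\ell}{\xi+\sqrt\ell}\right)^n$ with $n=\lceil M\rceil$. The kernel $\frac{1-b(\xi)b(\eta)}{\xi+\eta}$ has rank at most $n$. On $X_0$ we have $|b|\le e^{-cM/\sqrt\ell}=e^{-c\ell^{1/6}}$, so $\|bA_\sigma b\|_1=o(1)$ by \eqref{trace}. Thus $A-A'$ has rank at most $CM$ for some $A'$ with $\|A'\|_1\le\frac12$. Take $A''_\pm=\pm(I\pm A')^{-1}(A-A')$.
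\end{proof}

\subsection{Size of the dominant term}

\begin{prop}\label{PROP energy}
Uniformly on $\Delta$, \ $M^{-2}\log|a_S|\to\frac9{128}(2\gamma)^{4/3}$.
\end{prop}

\begin{proof}
It is enough to consider a sequence $\ell\to\infty$ along which $E$ converges. Let $G(x,y)=\log\left|\frac{x+y}{x-y}\right|$ be the Green function of the right half-plane, restricted to $x,y>0$. Write $Gp(x)=\int_0^\infty G(x,y)p(y)\D y$ and
\begin{equation*}
\mathcal E(p)=\gamma\int_0^\infty\frac{p(x)}x\D x-\int_0^\infty p\,Gp\D x,\qquad0\le p(x)\le\frac x{2\pi}.
\end{equation*}

The measures $M^{-1}\sum_{m\ge0}\delta_{\xi_m/\rho}$ converge on compact sets to $x\D x/2\pi$. Fix $\epsilon>0$, and consider sets $S'$ of indices $m\ge0$ with $\epsilon\le|\xi_m|/\rho\le1/\epsilon$. The weak limits of $M^{-1}\sum_{m\in S'}\delta_{\xi_m/\rho}$ are exactly the measures $p\D x$ on $[\epsilon,1/\epsilon]$ with $0\le p\le x/2\pi$. Along such a convergent sequence $M^{-2}\log|a_{S'}|\to\mathcal E(p)$. This follows from \eqref{size w}; the logarithmic singularity is harmless because $|\xi_m-\xi_n|/\rho\ge c\epsilon|m-n|/M$.

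By \eqref{submult} and \eqref{size w}, the elements of $S$ with $|\xi_m|<\epsilon\rho$ raise $\log|a_S|$ by at most $C\epsilon M^2$. By Lemma~\ref{LEM S}, the same is true of those with $|\xi_m|>\rho/\epsilon$. Hence $M^{-2}\log|a_S|$ converges to the supremum of $\mathcal E$ over admissible $p$ with compact support in $(0,\infty)$.

To find this supremum, take $b>0$ and consider $\Re\left[\left(1-\sqrt{1-\xi^2/b^2}\right)/\xi\right]$. This function is continuous in the closed right half-plane, is harmonic off $[b,\infty)$, and vanishes on the imaginary axis and at infinity. So it is a Green potential. The jump of its normal derivative shows that on $(0,\infty)$ it equals $2Gp_b$, where
\begin{equation*}
p_b(x)=\frac b{2\pi x^2\sqrt{x^2-b^2}}\quad(x>b),\qquad p_b(x)=0\quad(x\le b).
\end{equation*}
Thus $2Gp_b(x)\le1/x$, with equality for $x\ge b$. Also $\int p_b(x)x^{-1}\D x=1/(8b^2)$. Let
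\begin{equation*}
b_*=(2\gamma)^{1/3},\qquad p_*=\int_0^{b_*}\tfrac32b^2p_b\D b.
\end{equation*}
Since $\int_0^xb^3(x^2-b^2)^{-1/2}\D b=\frac23x^3$, we have $p_*\le x/2\pi$, with equality for $x\le b_*$. Moreover, $2Gp_*\le\gamma/x$, with equality for $x\ge b_*$. The kernel $G$ is positive definite, so for every admissible $p$
\begin{equation*}
\mathcal E(p)-\mathcal E(p_*)=\int\left(\frac\gamma x-2Gp_*\right)(p-p_*)\D x-\int(p-p_*)\,G(p-p_*)\D x\le0.
\end{equation*}
Truncating $p_*$ shows that the supremum equals $\mathcal E(p_*)$. Finally, $\int p_b\,Gp_{b'}\D x=1/(16b^2)$ for $b\ge b'$. Therefore $\mathcal E(p_*)=\frac3{32}b_*^4-\frac3{128}b_*^4=\frac9{128}b_*^4$.
\end{proof}

\section{The number of small singular values}

It remains to bound $\tau_\pm(\mu)$ from below. In this section we show that $I\pm A$ has few very small singular values. The reason is that the phase $\ell\xi_m$ of the weights is far from a quadratic polynomial in $m$ on ranges of length much greater than $\sqrt M$. Set
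\begin{equation*}
R=\log^6\ell,\qquad\varepsilon=e^{-M^{0.9}}.
\end{equation*}

\begin{prop}\label{PROP count}
Let $E\in\Delta$ and fix a sign. If $\|(I\pm A)u\|\le\varepsilon\|u\|$ for all $u$ in a subspace $V\subset L^2(|\mu|)$, then $\dim V\le CM/R$.
\end{prop}

We argue by contradiction. In Section~\ref{SECT special} we select an element of $V$ whose Cauchy transform decays away from the real axis. In Section~\ref{SECT local} we rewrite the equation that it nearly solves as an interpolation condition at the integers. In Section~\ref{SECT shift} we compare this condition with a translate of itself.

\subsection{A special approximate solution}\label{SECT special}

Write $u_m=u(\eta_m)$. Let $v$ be the restriction of $u$ to the atoms with $m\ge0$ and $\rho/R\le|\xi_m|\le R\rho$, extended by zero. Then $g=Av$ is a rational function. With $d=\lceil M^{0.95}\rceil$, impose the following linear conditions on $u\in V$:
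\begin{enumerate}
\item[(a)] $u_m=0$ if $m\ge0$ and $|\xi_m|<\rho/R$, and also if $m\in S$ and $|\xi_m|>R\rho/8$;
\item[(b)] $Au$ vanishes to order $d$ at the points $2^jR\rho$, $0\le j\le\log_2\ell$;
\item[(c)] $g$ vanishes to order $d$ at $i\rho$ and at $-i\rho$.
\end{enumerate}
By Lemma~\ref{LEM S} there are at most $CM/R$ conditions. Assume that $\dim V$ is larger, and let $u$ satisfy them, with $\|u\|=1$.

By (a), the function $Au$ is holomorphic and bounded by $\ell^C$ in the half-plane $\Re\xi>R\rho/4$. In the hyperbolic metric of this half-plane, every $\xi\in X_0$ with $|\xi|>R\rho$ is at a bounded distance from one of the points in (b). By the Schwarz lemma, $|Au(\xi)|\le\ell^Ce^{-cd}$ at such $\xi$. The $L^2$ norm of $Au$ on $X\setminus X_0$ is at most $e^{-c\ell}$. Since $\|u\pm Au\|\le\varepsilon$, we conclude that $\|u-v\|\le2\varepsilon$. Hence $\|v\|\ge\frac12$ and
\begin{equation}\label{approx}
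|\mu_m|^{1/2}\,|v_m\pm g(\eta_m)|\le\ell^C\varepsilon,\qquad0\le m\le m_T.
\end{equation}
There is an index $n\ge0$ with $\rho/R\le|\xi_n|\le R\rho$ and $|\mu_n|^{1/2}|v_n|\ge2/\ell$. By \eqref{approx}, $|\mu_n|^{1/2}|g(\eta_n)|\ge1/\ell$. Since $|g(\eta_n)|\le\ell^C$ and $\Res_{-\eta_n}g=\mu_nv_n$, we obtain
\begin{equation}\label{peak}
|\mu_n|\ge\ell^{-C},\qquad\left|\Res_{\xi_n}\left[g(\xi)g(-\xi)\right]\right|\ge\ell^{-2}.
\end{equation}

\subsection{The local equation}\label{SECT local}

Let $r=\lfloor M^{0.8}\rfloor+\frac12$. For $|\zeta|\le2r$ put $\xi=\xi(\zeta)=\sqrt{\xi_n^2+4\pi\zeta}$. Then $\xi(k)=\xi_{n+k}$ for integer $k$, and $\xi(\zeta)=|\xi_n|(1+o(1))$. Let
\begin{equation*}
\Omega=\{|\zeta|\le2r,\ \dist(\zeta,\ZZ)\ge\tfrac14\}.
\end{equation*}
On $\Omega$ both $|g(\xi)|$ and $|g(-\xi)|$ are at most $\ell^C$. The poles of $g$ lie in a strip $|\Im\xi|\le CR/\rho$, and $|g|\le\ell^C$ outside the strip of twice this width. Apply the Schwarz lemma in the two remaining half-planes, using (c). For $|\xi|\le2R\rho$ it improves the bound by the factor $C\exp(-cd\,|\Im\xi|/(R^2\rho))$. Since $\Im\xi=(2\pi\Im\zeta-\gamma)/\Re\xi$, this gives
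\begin{equation}\label{decay}
|g(\xi)|+|g(-\xi)|\le\ell^Ce^{-\kappa|\Im\zeta|}\quad\text{on }\Omega,\qquad\kappa=M^{-0.06}.
\end{equation}
Next,
\begin{equation}\label{B slow}
\left|\frac{\mathrm d}{\mathrm d\zeta}\log B(\xi)\right|=\left|\sum_{m\in S}\frac{\xi_m}{\xi}\,\frac1{\zeta+n-m}\right|\le CR^2\quad\text{on }\Omega.
\end{equation}
Indeed, the terms with $m\le2n$ contribute $O(\log\ell)$. Each of the $O(M)$ other terms is $O(1/n)$, and $n\ge cM/R^2$.

Let $B_0=|B(\xi(\frac12))|$ and $|m-n|\le\frac32r$. Call a positive quantity \emph{moderate} if its logarithm is $O(R^3r)$. By \eqref{B slow}, $|B(\xi)|/B_0$ is moderate on $\Omega$. By the maximum principle, so are $|B(\xi_m)|/B_0$ for $m\notin S$ and $|B'(\xi_m)|/B_0$ for $m\in S$. By \eqref{size w}, $|w_m/w_n|$ is moderate. Since $|\mu_n|$ is moderate by \eqref{peak}, it follows that $B_0^2|w_m|$ and $|\mu_m|$ are moderate as well.

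We now undo the reflection by setting $f=Bg$. A direct calculation gives
\begin{equation*}
\Res_{-\xi_m}f\pm w_mf(\xi_m)=(v_m\pm g(\eta_m))\cdot
\begin{cases}
\mu_m/B(\xi_m),&m\notin S,\\
\mp1/B'(\xi_m),&m\in S.
\end{cases}
\end{equation*}
Define
\begin{equation*}
P(\zeta)=\frac{B(\xi)g(\xi)}{B_0},\qquad Q(\zeta)=\frac{B_0\,g(-\xi)}{B(\xi)},\qquad W(\zeta)=\pm\frac{iB_0^2}{2\pi}e^{i\ell\xi}\Phi(\xi)^2.
\end{equation*}
The function $P=f(\xi)/B_0$ is holomorphic, and $|P|\le e^{CR^3r}$ for $|\zeta|\le\frac32r$. The function $Q=B_0f(-\xi)$ has at most simple poles, located at the integers. Since $R^3r=o(M^{0.9})$, the above calculation together with \eqref{approx} and \eqref{weights} gives
\begin{equation}\label{interp}
\Res_kQ=W(k)P(k)+O(\varepsilon^{1/2}),\qquad k\in\ZZ,\quad|k|\le\tfrac32r.
\end{equation}

\subsection{Comparison with a translate}\label{SECT shift}

We have $\ell\xi''=-4\pi^2\ell/\xi^3=O(R^3)$ and $\ell\xi'''=24\pi^3\ell/\xi^5=O(R^5/M)$. The function $\xi(\zeta)$ is real on the horizontal line through $\zeta_0=i\gamma/2\pi$. By Dirichlet's approximation theorem there are integers $p$ and $1\le q\le M^{0.1}$ such that $|q\ell\xi''(\zeta_0)-2\pi p|\le CM^{-0.1}$. For $|\zeta|\le r$ set
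\begin{equation*}
Z(\zeta)=\frac{W(\zeta)}{W(\zeta+q)}e^{2\pi ip\zeta},\qquad\chi(\zeta)=\ell\left[\xi(\zeta+q)-\xi(\zeta)\right]-2\pi p\zeta.
\end{equation*}
Then $\log|Z|=\Im\chi+O(1)$. On the line through $\zeta_0$ we have $\Im\chi=-p\gamma=O(R^3q)$. Throughout the disc $|\chi'|\le CM^{-0.1}+CqrR^5/M\le\kappa$. Therefore
\begin{equation}\label{Z}
\big|\log|Z(\zeta)|\big|\le CR^3q+\kappa|\Im\zeta|.
\end{equation}
Consider the function
\begin{equation*}
F(\zeta)=Q(\zeta)P(\zeta+q)-Z(\zeta)\,Q(\zeta+q)P(\zeta).
\end{equation*}
By \eqref{interp} the main terms of its residues cancel, and the residues are $O(\varepsilon^{1/3})$. On the circle $|\zeta|=r$, the estimates \eqref{decay}, \eqref{B slow} and \eqref{Z} give $|F|\le\exp(M^{0.11}-\kappa|\Im\zeta|)$. Subtract from $F$ its principal parts in the disc; their sum is $O(\varepsilon^{1/4})=o(e^{-\kappa r})$ on $\Omega$. The logarithm of the modulus of the difference is subharmonic, and estimating it by the Poisson integral we find
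\begin{equation}\label{F small}
|F(\zeta)|\le e^{-cM^{0.74}},\qquad\zeta\in\Omega,\quad|\zeta|\le r/2.
\end{equation}

Let $r_1=M^{0.6}$. The functions $G_1=g(\xi)\sin\pi\zeta$ and $G_2=g(-\xi)\sin\pi\zeta$ are holomorphic and bounded by $e^{Cr_1}$ in $|\zeta|\le4r_1$. By \eqref{peak} and \eqref{decay}, both have modulus at least $\ell^{-C}$ at some point of the circle $|\zeta|=\frac14$. So Lemma~\ref{LEM Cartan} applies with $\Lambda=Cr_1$. In particular, the mean value of $|G_j'/G_j|$ over $|\zeta|\le2r_1$ is bounded. Hence the mean value of $\big|\log|G_j(\zeta+q)/G_j(\zeta)|\big|$ over $|\zeta|\le r_1$ is $O(q)$. Call a point of the disc $|\zeta|\le r_1$ \emph{good} if
\begin{equation*}
|\Im\zeta|\ge1,\qquad|G_j(\zeta)|\ge e^{-r_1\log\ell},\qquad\left|\log\left|\frac{G_j(\zeta+q)}{G_j(\zeta)}\right|\right|\le q\log\ell,\qquad j=1,2.
\end{equation*}
The good points fill all but a fraction $o(1)$ of the disc. At a good point \eqref{B slow} gives
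\begin{equation*}
|Q(\zeta)P(\zeta+q)|\ge e^{-M^{0.61}},\qquad\left|\log\left|\frac{Q(\zeta+q)P(\zeta)}{Q(\zeta)P(\zeta+q)}\right|\right|\le CR^2q.
\end{equation*}
By the first inequality and \eqref{F small}, the ratio of the two terms of $F$ is $1+o(1)$. The second inequality then shows that
\begin{equation}\label{chi small}
|\Im\chi|\le CR^2q\quad\text{at all good points}.
\end{equation}
Let $h=r_1/4$, and choose $\zeta$ so that $\zeta$, $\zeta+h$, $\zeta+ih$ and $\zeta+h+ih$ are all good. Since $\chi''=24\pi^3q\ell|\xi_n|^{-5}(1+o(1))$, we have
\begin{equation*}
\chi(\zeta+h+ih)-\chi(\zeta+h)-\chi(\zeta+ih)+\chi(\zeta)=24\pi^3i\,h^2q\ell|\xi_n|^{-5}(1+o(1)).
\end{equation*}
The imaginary part of the right side is at least $cqM^{0.2}/R^5$. This contradicts \eqref{chi small} and proves Proposition~\ref{PROP count}.\qed

\section{The smallest singular value}

One of the operators $I\pm A$ is singular whenever $e^{-iE}$ is an eigenvalue, so the inverses cannot be bounded on all of $\Delta$. One point of $\Delta$ will be enough. Set $\Theta=M\log^5\ell$.

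\begin{prop}\label{PROP inverse}
For every large $\ell$ there is $E\in\Delta$ at which $\|(I\pm A)^{-1}\|\le e^{4\Theta}$ for both signs.
\end{prop}

By Proposition~\ref{PROP formula}, $\tau_+\tau_-$ has finitely many zeros in $\Delta$. Away from them define
\begin{equation*}
N_\pm=N_\pm(E)=1+\int|f_\pm|\D|\nu|.
\end{equation*}
In Lemma~\ref{LEM inverse} we bound the inverses in terms of $N_+N_-$. In Lemma~\ref{LEM origin} we show that $N_\pm$ is controlled by the values of $f_\pm$ near $\xi=0$. Proposition~\ref{PROP identities} will then prevent $N_+N_-$ from being large throughout $\Delta$.

\begin{lemma}\label{LEM inverse}
$\|(I\pm A)^{-1}\|\le e^{CM\log\ell}N_+N_-$.
\end{lemma}

\begin{proof}
Let $g_\pm=f_\pm/B$. Expanding $1/B(\xi)$ and $1/[B(\xi)(\xi+\eta)]$ in partial fractions, we get from \eqref{f}
\begin{equation*}
g_\pm(\xi)=1+\sum_{m\in S}\frac{f_\pm(\xi_m)}{B'(\xi_m)(\xi-\xi_m)}\mp\int\frac{B(\eta)f_\pm(\eta)}{\xi+\eta}\D\nu(\eta).
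\end{equation*}
For $m\in S$ we have $g_\pm(-\xi_m)=\pm w_mB'(\xi_m)f_\pm(\xi_m)$. So the formula says that $(I\pm A)g_\pm=1$. Moreover, $|f_\pm|\le CN_\pm$ and $|B|\le e^{CM}$ on $X$, while $|B'(\xi_m)|\ge e^{-CM\log\ell}$ for $m\in S$. Hence the same formula gives $\|g_\pm\|\le e^{CM\log\ell}N_\pm$.

The next step is the usual computation for integrable kernels (cf.\ \cite{IIKS}). Write $\xi$ for multiplication by $\xi$, and $(a\otimes b)u=a\int bu\D\mu$. Then $\xi A+A\xi=1\otimes1$. The operators $(I\pm A)^{-1}$ preserve the domain of $\xi$, because $A$ has a bounded kernel and $\xi\in L^2(|\mu|)$. Since $A$ is symmetric for the bilinear form $\int uv\D\mu$, we find
\begin{equation*}
(I\mp A)^{-1}\xi-\xi(I\pm A)^{-1}=\pm\,g_\mp\otimes g_\pm.
\end{equation*}
Subtracting these two relations, we see that the Hilbert--Schmidt operator $Y=(I-A)^{-1}-(I+A)^{-1}$ has kernel $[g_-(\xi)g_+(\eta)+g_+(\xi)g_-(\eta)]/(\xi+\eta)$. Thus $\|Y\|\le C\ell\|g_+\|\|g_-\|$. It remains to note that $(I\pm A)^{-1}=I\mp\frac12(I\mp A)Y$.
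\end{proof}

Fix $r_0>0$ so small that all nodes satisfy $|\xi_m|>5r_0$, and $16r_0^2$ is less than the radius of $\Delta$. By \eqref{f}, $|f_\pm|\le CN_\pm$ in the disc $|\xi|\le4r_0$.

\begin{lemma}\label{LEM origin}
$\max_{|\xi|\le r_0}|f_\pm|\ge e^{-M\log^3\ell}N_\pm$.
\end{lemma}

\begin{proof}
Suppose that this fails for arbitrarily large $\ell$. Let $F=f_\pm/N_\pm$, so that
\begin{equation}\label{normalized}
\frac1{N_\pm}+\int|F|\D|\nu|=1.
\end{equation}
Let $p(\xi)$ be the product of the $O(M)$ factors $(\xi+\xi_m)/(10\rho)$ with $|\xi_m|\le5\rho$. By \eqref{f} and \eqref{normalized}, $pF$ is holomorphic and bounded by $1$ in $|\xi|\le4\rho$. By the three circles theorem, $|pF|\le e^{-cM\log^2\ell}$ for $|\xi|\le3\rho$. We have $|p'|\ge e^{-CM\log\ell}$ at the zeros of $p$, and $|p|\ge e^{-CM}$ on the segment $[\rho-i\rho,\rho+i\rho]$. Therefore $e^{-cM\log^2\ell}$ is an upper bound both for $|F|$ on this segment and for the numbers $|w_mF(\xi_m)|=|\Res_{-\xi_m}F|$ with $|\xi_m|\le3\rho$.

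In the half-plane $\Re\xi\ge\rho$ the function $F$ is holomorphic and bounded by $1$. At a point $\eta\in X_0$ with $|\eta|>3\rho$ the segment has harmonic measure at least $c\rho/|\eta|$. As $M\rho=\ell$, we get
\begin{equation*}
|F(\eta)|\le\exp\left(-c\,\ell\log^2\ell/|\eta|\right).
\end{equation*}
Together with \eqref{size w}, \eqref{X0} and the bound $|F|\le C$ on $X$, these estimates give $\int|F|\D|\nu|=o(1)$. Evaluating \eqref{f} at $\xi=\rho$, we then get $1/N_\pm=o(1)$. This contradicts \eqref{normalized}.
\end{proof}

The remaining argument is modeled on the proof of the Grauert--M\"ulich theorem for vector bundles: if $f_+$ and $f_-$ were too large, the ratio $\psi_+(\xi)/\psi_+(-\xi)$ would be nearly constant along the curves $E-\xi^2/2=\text{const}$.

\begin{proof}[Proof of Proposition~\ref{PROP inverse}]
By Lemma~\ref{LEM inverse}, it suffices to find a point where $N_+N_-\le e^{3\Theta}$. Assume that for arbitrarily large $\ell$ there is none.

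By Lemma~\ref{LEM origin} and Lemma~\ref{LEM Cartan}(i), for each $E\in\Delta$ with $\tau_+\tau_-\ne0$ the four inequalities
\begin{equation}\label{typical}
|f_\pm(E,\xi)|\ge e^{-\Theta}N_\pm(E),\qquad|f_\pm(E,-\xi)|\ge e^{-\Theta}N_\pm(E)
\end{equation}
hold in the disc $|\xi|\le r_0$ outside a set of area $Ce^{-c\log^2\ell}$. The substitution $E=E_0+\xi^2/2$ preserves volume in $\CC^2$. So by Fubini's theorem there is $E_0$, in the disc concentric with $\Delta$ and of half its radius, with the following property: \eqref{typical} holds with $E=E_0+\xi^2/2$ for all $|\xi|\le r_0$ outside a set $\mathcal B$ of area $Ce^{-c\log^2\ell}$. In the rest of the proof all functions are evaluated at $E=E_0+\xi^2/2$, which lies in $\Delta$ for $|\xi|\le4r_0$. Put $\Psi(\xi)=\psi_+(E_0+\xi^2/2,\xi)$.

We first need a crude bound for $\Psi'/\Psi$. The operator $A_\nu$ is the sum of an operator of rank $O(\ell^2)$ and norm at most $e^{C\ell}$, and an operator of bounded trace norm. Hence $\det(I+|A_\nu|)\le e^{C\ell^3}$. This determinant bounds both $|\tau_\pm|$ and $\|\tau_+(I+A_\nu)^{-1}\|$. So $\tau_\pm$ and $\tau_+f_+$, which are holomorphic by Fredholm's formulas, are bounded by $e^{C\ell^3}$ for $|\xi|\le4r_0$. By \eqref{crude D} and the three circles theorem, $|D|\ge e^{-C\ell^2}$ at some point with $|\xi|\le r_0$. At that point $|\tau_+|\ge e^{-C\ell^3}$, by Proposition~\ref{PROP formula}. By Lemma~\ref{LEM Cartan}(i) a bound of this form holds on half of the disc, and so $|\tau_+f_+|\ge e^{-C\ell^3}$ at some point outside $\mathcal B$. Applying Lemma~\ref{LEM Cartan}(ii) to $\tau_+$ and to $\tau_+f_+$ we obtain
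\begin{equation}\label{logder}
\|\Psi'/\Psi\|_{L^{3/2}(|\xi|\le r_0)}\le C\ell^3.
\end{equation}

Now let $\mathfrak m(\xi)=\Psi(\xi)/\Psi(-\xi)$. By \eqref{Lax}, $\Psi'/\Psi=\beta f_-/f_+$. The value of $E$, and hence that of $\beta$, is the same at $\xi$ and $-\xi$. So \eqref{Wronskian} gives
\begin{equation*}
\frac{\mathfrak m'(\xi)}{\mathfrak m(\xi)}=\frac{\Psi'(\xi)}{\Psi(\xi)}+\frac{\Psi'(-\xi)}{\Psi(-\xi)}=\frac{\Psi'(\xi)}{\Psi(\xi)}\cdot\frac2{f_-(\xi)f_+(-\xi)}.
\end{equation*}
Outside $\mathcal B$ the last factor has modulus at most $2e^{-\Theta}$, by \eqref{typical} and our assumption. On $\mathcal B$ we use the middle expression and H\"older's inequality. In view of \eqref{logder}, $\mathfrak m'/\mathfrak m\to0$ in $L^1(|\xi|\le r_0)$. The function $\log|\mathfrak m|$ is odd, and its gradient has modulus $|\mathfrak m'/\mathfrak m|$. By the Poincar\'e inequality, $\log|\mathfrak m|\to0$ in $L^1$ as well.

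On the other hand, \eqref{typical} and the bound $|f_+|\le CN_+$ show that $\log|\mathfrak m(\xi)|=-\ell\Im\xi+O(\Theta)$ outside $\mathcal B$. Since $\Theta=o(\ell)$, this is a contradiction.
\end{proof}

\section{The limiting distribution}

We now collect the estimates and prove the results of Section~3.

\begin{proof}[Proof of Theorem~\ref{THM det}]
Let $u_\omega=\omega^{-2/3}\log|D|$, and recall that $M^2=4\omega^{2/3}$. By Propositions~\ref{PROP formula} and~\ref{PROP energy} and Lemma~\ref{LEM flip}(i),
\begin{equation*}
u_\omega(e^{iE})=U(e^{iE})+4M^{-2}\log|\tau_+(\mu)\tau_-(\mu)|+o(1)
\end{equation*}
uniformly on $\Delta$. By Lemma~\ref{LEM flip}(iii), the middle term is bounded above by $o(1)$.

For a lower bound, take $E$ from Proposition~\ref{PROP inverse}. In Lemma~\ref{LEM flip}(iii) we have $|\det(I\pm A')|\ge\frac12$ and $\|I\pm A'\|\le\frac32$. The operator $I+A''_\pm$ is the orthogonal sum of an identity operator and a matrix of size at most $CM$. By Proposition~\ref{PROP count}, at most $CM/R$ singular values of this matrix are smaller than $\frac23\varepsilon$. By Proposition~\ref{PROP inverse}, none is smaller than $\frac23e^{-4\Theta}$. Hence
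\begin{equation*}
\log|\tau_\pm(\mu)|\ge-CM^{1.9}-\frac{CM\Theta}R\ge-\frac{CM^2}{\log\ell}.
\end{equation*}
We have shown that every point of $\{|z|>1\}$ has arbitrarily small compact neighborhoods $\mathcal O$ such that
\begin{equation}\label{max}
\max_{\mathcal O}\,(u_\omega-U)\to0.
\end{equation}

By \eqref{max} and the maximum principle, the subharmonic functions $u_\omega$ are bounded above on compact subsets of $\CC$, uniformly for large $\omega$. Also $u_\omega(0)=0$. By the compactness theorem \cite[Theorem 4.1.9]{H}, every sequence $\omega\to\infty$ has a subsequence along which $u_\omega$ converges in $L^1_{\mathrm{loc}}$ to a subharmonic function $u$, and
\begin{equation*}
\limsup\,\max_{\mathcal O}\,(u_\omega-U)\le\max_{\mathcal O}\,(u-U)\qquad\text{for every compact set }\mathcal O.
\end{equation*}
For $|z|>1$, \eqref{max} gives $u\le U$ almost everywhere. It also gives $\max_{\mathcal O}(u-U)\ge0$ for arbitrarily small neighborhoods of each such point, so $u\ge U$ there by upper semicontinuity. Thus $u=U$ almost everywhere in $|z|>1$, and hence everywhere in that region. By the maximum principle $u\le0$ in the closed unit disc. Since $u(0)\ge0$, it follows that $u=0$ in the open disc. So every limit equals $U$.
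\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM main}]
The Riesz measure of $u_\omega$ is $\omega^{-2/3}\sum_{\lambda_n\ne0}\delta_{1/\lambda_n}$. By Theorem~\ref{THM det} it converges on compact sets to the Riesz measure of $U$. The latter is rotation invariant, and for $\gamma\ge0$ the mass that it gives to the disc $|z|\le e^\gamma$ is
\begin{equation*}
\frac{\mathrm d}{\mathrm d\gamma}\left[\tfrac9{16}(2\gamma)^{4/3}\right]=\tfrac32(2\gamma)^{1/3}.
\end{equation*}
In particular, it does not charge circles centered at the origin or rays issuing from it. So the masses of the sector $\{0<|z|<1/r,\ \overline z/|z|\in J\}$ converge, and taking $\gamma=\log(1/r)$ gives the theorem.
\end{proof}

\end{document}
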